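\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{question}{Question}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mil}{Mil}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
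\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ph}{\varphi}

\begin{document}
\title{Symbols and transfers in $K_2$ of division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  The group $K_2$ of a field, or of a quaternion algebra, is generated by
  Steinberg symbols.  We show that this fails for some central division
  algebra of each degree divisible by $8$ or by the square of an odd prime.
  When the degree is divisible by the cube of a prime, $K_2$ need not even be
  generated by transfers from finite splitting fields.  For every prime $p$
  there is such an algebra of degree $p^3$ over $\Q(t_1,t_2,t_3)$, and its
  reduced norm on $K_2$ takes values outside the group generated by norms from
  splitting fields.
\end{abstract}
\maketitle

Let $D$ be a division algebra of finite dimension over its center $F$.  Every
element of $D$ lies in a maximal subfield, so $K_1(D)$ is generated by classes
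which come from commutative fields.  This is the reason why the reduced norms
from $D$ form exactly the group generated by norms from its splitting fields.
This paper asks whether $K_2(D)$ can be reached from commutative fields in the
same way.

Two commuting units $u,w$ of a ring have a Steinberg symbol $\{u,w\}$ in $K_2$,
and Matsumoto's theorem presents $K_2$ of a field in terms of these symbols
\cite{Mil}.  Rehmann \cite{Reh} extended the presentation to division rings.
In his version, a general element of $K_2(D)$ is attached to a relation
$[u_1,w_1]\cdots[u_g,w_g]=1$ in $D^*$, and symbols are the case $g=1$.  Write
$\Sym(D) \subseteq K_2(D)$ for the subgroup generated by symbols.  It is also
the subgroup generated by the images of $K_2$ of the subfields of $D$.
\begin{question} \label{q:sym}
  Is $K_2(D)=\Sym(D)$?
\end{question}
The answer is yes for quaternion algebras, by work of Rehmann and Stuhler
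\cite{RS}; see also Alperin and Dennis \cite{AD}.  For algebras over local and
global fields, symbols and norms were studied in \cite{RS} and by Bak and
Rehmann \cite{BR}.

A larger supply of elements comes from pairs of commuting invertible
\emph{matrices} over $D$.  Their symbols are called \emph{Milnor elements}, and
we write $\Mil(D)$ for the group they generate.  This is also the subgroup
generated by the transfers $K_2(K) \cong K_2(D \otimes_F K) \to K_2(D)$ from all
finite splitting fields $K$ of $D$ (Lemma \ref{lem:transfer}).
\begin{question} \label{q:mil}
  Is $K_2(D)=\Mil(D)$?
\end{question}
This is the case of central simple algebras of a problem of Bass, recorded in
1973 by Dennis and Stein \cite{DS} and discussed by Moravec \cite{Mor}.  To our
knowledge, both questions have remained open for central division algebras.  We
answer both in the negative.
\begin{thmA} \label{thmA}
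  Let $n$ be divisible by $8$ or by the square of an odd prime, and let $k$ be
  any field.  Over some finitely generated extension of $k$ there is a central
  division algebra $D$ of degree $n$ such that $K_2(D)$ is not generated by
  Steinberg symbols.
\end{thmA}
\begin{thmA} \label{thmB}
  Let $p$ be a prime, let $n=p^rm$ with $r \geq 3$ and $p \nmid m$, and let $k$
  be any field.  Over some finitely generated extension $F$ of $k$ there is a
  central division algebra $D$ of degree $n$ which admits a surjection
  $$K_2(D)/\Mil(D) \twoheadrightarrow (\Z/p)^{\binom{r}{2}}.$$
  If $k$ is a number field, one can take $F=k(t_1,\ldots,t_r)$.
\end{thmA}
In the second theorem the failure can be seen in $K_2$ of the center, by means
of the reduced norm $\Nrd:K_2(D) \to K_2(F)$ of Merkurjev and Suslin
\cite{MS,Sus}.  Thus the classical description of the group of reduced norms
does not carry over from $K_1$ to $K_2$.
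\begin{thmA} \label{thmC}
  For every prime $p$ there is a central division algebra $D$ of degree $p^3$
  over $F=\Q(t_1,t_2,t_3)$ such that $\Nrd K_2(D)$ is not contained in
  $\sum_K N_{K/F}K_2(K)$, where $K$ runs over all finite splitting fields of
  $D$.
\end{thmA}

\subsection*{Examples and methods}
A relation among $g$ commutators is a map from a closed surface of genus $g$ to
a classifying space.  So both questions ask whether certain homology classes of
surfaces are sums of classes of tori.

Our algebras are made from a Galois extension $L/F_0$ with abelian group $G$
and a class $\beta \in H^2(G,L^*)$.  They contain a group of monomials $\cG$,
which is an extension
$$1 \to L^* \to \cG \to \Z^r \to 1$$
whose class is pulled back from $\beta$.  This class is the obstruction to
lifting a surface from $\Z^r$ to $\cG$.  To lift a torus, we have to kill a
commutator using only the two automorphisms of $L$ which occur along that
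torus.  If we may first add handles, then all of $G$ is available.  When
$r \geq 3$ the second problem can be solvable although the first is not.

Take $G=(\Z/p)^r$.  Adding handles always succeeds if $\beta$ is a sum of
corestrictions from proper subgroups.  On the other hand, tori are obstructed
if $\beta$ has order $p^2$ on every subgroup of order $p^2$.  The two
conditions are compatible.  For example, for $p=2$ and $r=3$, choose a
triquadratic field $L/\Q$ such that each of the seven subgroups of order $4$ is
the decomposition group at two primes.  Let $\beta$ have invariants $1/4$ and
$-1/4$ at each of these pairs of primes and $0$ elsewhere.

To pass from monomials to arbitrary commuting matrices, we use a valuation to
define a homomorphism $\theta:K_2(D) \to \Lambda^2\Q^r$.  On a surface in $\cG$
it returns the homology class of the projected surface in $\Z^r$.  On a
transfer from a splitting field, its value is controlled by the ramification
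index and the residue degree of that field, and we show that it lies in
$p\Lambda^2\Z^r$.  This gives Theorems \ref{thmB} and \ref{thmC}.

In degree $p^2$ there is no third automorphism to use.  Instead we map $D^*$ to
a finite $p$-group in which a relation $[x,a]=[y,b]$ holds and is not accounted
for by commuting pairs.

\subsection*{Corollaries and other results}
Theorem \ref{thmB} propagates to higher $K$-groups: for each $q \geq 2$, the
group $K_q$ of a central division algebra need not be generated by transfers
from splitting fields (Corollary \ref{cor:higher}).  It also has a purely
group-theoretic form.  The elementary groups $E_N(D)$, $N \geq 3$, can have
non-split central extensions in which commuting elements always have commuting
lifts (Corollary \ref{cor:ext}).  In the language of \cite{Mor}, these groups
have nonzero Bogomolov multiplier, in contrast with the finite simple groups
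\cite{Kun}.

\subsection*{Related work and further directions}
The algebras we use are the generic abelian crossed products of Amitsur and
Saltman \cite{AS}.  The obstruction to lifting tori is their notion of
nondegeneracy, whose behavior under extensions of degree prime to $p$ was
studied by McKinnie \cite{McK}.  Building such algebras from arithmetic data on
a residue field goes back to Platonov \cite{Pla}; see also Brussel \cite{Bru}.
In the computation of $SK_1$ of their completions one meets the cokernel of a
commutator map $\Lambda^2G \to \hat H^{-1}(G,L^*)$; see \cite{HW,TW}.  The
classes in Theorem \ref{thmB} come from the kernel of this map.

The finite group in Section \ref{S:square} is of the type used by Saltman
\cite{Sal84} and Bogomolov \cite{Bog} for Noether's problem.  The divisor
sequence through which we pass from a lattice to a field is standard in
multiplicative invariant theory \cite{Sal87}.  Tignol's indecomposable algebras
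of degree $p^2$ \cite{Tig} are an earlier instance of a phenomenon of this kind
which needs $p$ to be odd.

Our theorems do not cover every degree.  They leave Question \ref{q:sym} open
in degree $4$ and in odd prime degree, and Question \ref{q:mil} open in degree
$p^2$.  For square-free degree, see the work of Kahn and Levine \cite{KL}, who
study $K_2(D)$ by means of algebraic cycles.

\subsection*{Outline of the paper}
Section \ref{S:prelim} collects the facts about $K_2$ that we need, and Section
\ref{S:alg} constructs the algebras.  In Section \ref{S:theta} we define
$\theta$ and evaluate it on surfaces and on transfers.  Section \ref{S:ex}
produces the classes $\beta$ and proves Theorems \ref{thmB} and \ref{thmC} and
their corollaries.  Section \ref{S:square} treats degrees divisible by an odd
square and proves Theorem \ref{thmA}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries on $K_2$} \label{S:prelim}

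We write $[u,w]=uwu^{-1}w^{-1}$, and we write $K$-groups and cohomology groups
additively.  For a ring $R$, the Steinberg group $\St(R)$ is the universal
central extension of the elementary group $E(R)$, and its kernel is
$K_2(R) \cong H_2(E(R);\Z)$ \cite[\S5]{Mil}.  A relation $\prod_i[X_i,Y_i]=1$ in
$E(R)$ defines a homomorphism from the fundamental group of a closed oriented
surface.  The image of the fundamental class is the product
$\prod_i[\tilde X_i,\tilde Y_i] \in K_2(R)$, where tildes denote arbitrary lifts
to $\St(R)$.  For a single commuting pair this element is written $X \star Y$.

For units $u,w \in R^*$, put
$$d_u=\diag(u,u^{-1},1),\qquad d'_w=\diag(w,1,w^{-1}),\qquad
c(u,w)=[\tilde d_u,\tilde d'_w] \in \St(R).$$
The element $c(u,w)$ lies over $\diag([u,w],1,1)$.  Hence
$\prod_i c(u_i,w_i) \in K_2(R)$ whenever $\prod_i[u_i,w_i]=1$.  If $u$ and $w$
commute, then $c(u,w)$ is the Steinberg symbol $\{u,w\}$.  Matsumoto's theorem
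\cite[\S11]{Mil} says that for a field $K$, the symbol identifies $K_2(K)$ with
the quotient of $K^* \otimes K^*$ by the elements $a \otimes (1-a)$.

\begin{defn}
  Let $W$ be a finitely generated projective right $R$-module with commuting
  automorphisms $X$ and $Y$.  These make $W$ a module over
  $\Z[z_1^{\pm1},z_2^{\pm1}]$, and tensoring with $W$ is an exact functor from
  finitely generated projective modules over this ring to those over $R$.  The
  \emph{Milnor element} $\{X,Y\}_W \in K_2(R)$ is the image of $\{z_1,z_2\}$
  under this functor.  The subgroup generated by all Milnor elements is
  $\Mil(R)$.
\end{defn}
For $W=R^j$ this element is $d_X \star d'_Y$, formed with block matrices.  In
particular, $\Sym(R) \subseteq \Mil(R)$.  Exact functors, such as Morita
equivalences and extension or finite restriction of scalars, take Milnor
elements to Milnor elements.  By Quillen's additivity theorem \cite[\S3]{Qui},
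$\{X,Y\}_W$ is additive over short exact sequences of triples $(W,X,Y)$.

\begin{lem} \label{lem:star}
  If $X,Y \in E_j(R)$ commute, then $X \star Y=\{X,Y\}_{R^j}$.  In particular,
  for diagonal matrices of determinant $1$ over a field,
  $\diag(a_i) \star \diag(b_i)=\sum_i\{a_i,b_i\}$.
\end{lem}
\begin{proof}
  Lift each of the three blocks of $d_X$ and $d'_Y$ to a word in the Steinberg
  generators whose indices lie in that block.  Generators belonging to
  different blocks commute.  Therefore $d_X \star d'_Y$ is the product of three
  commutators, one for each block.  The first is $X \star Y$ and the other two
  are trivial.  The second assertion follows by additivity.
\end{proof}

Now let $A$ be a central simple algebra of degree $n$ over a field $F$, and
write $A_K=A \otimes_F K$.  If $K/F$ is a finite extension which splits $A$,
the simple right $A_K$-module $W_K$ has dimension $n$ over $K$.  The
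\emph{transfer} is the composition of Morita equivalence and restriction of
scalars,
$$\tr_K:K_q(K) \cong K_q(A_K) \to K_q(A).$$
It is induced by $V \mapsto V \otimes_K W_K$, so
$\tr_K\{a,b\}=\{a,b\}_{W_K}$.  For $A=F$ it is the norm $N_{K/F}$.  Given an
algebraically closed field $\Omega \supseteq F$, we also have the map
$$\rho:K_2(A) \to K_2(A_\Omega) \cong K_2(\Omega).$$

\begin{lem} \label{lem:transfer}
  Let $K$ run over the finite splitting fields of $A$.
  \begin{enumerate}
  \item $\Mil(A)=\sum_K \tr_KK_2(K)$.
  \item If $[K:F]_i$ is the inseparable degree and $\iota$ runs over the
    $F$-embeddings $K \to \Omega$, then
    $$\rho(\tr_K\{a,b\})=[K:F]_i\sum_\iota\{\iota a,\iota b\}.$$
  \item If $A$ is a division algebra, then $nK_2(A) \subseteq \Mil(A)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  (1) Transfers lie in $\Mil(A)$ because $K_2(K)$ is generated by symbols.
  Conversely, consider $\{X,Y\}_W$.  By additivity we may assume that $W$ is a
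  simple module over $F[X,Y] \otimes_F A$.  Then $F[X,Y]$ acts through a finite
  field extension $K'$ of $F$.  The endomorphisms of the $A_{K'}$-module $W$
  form a division algebra Brauer equivalent to $A_{K'}$.  A maximal subfield
  $K$ of this algebra splits $A$ and contains $X$ and $Y$, and $W$ is a simple
  $A_K$-module.  So $\{X,Y\}_W=\tr_K\{X,Y\}$.

  (2) Let $U$ be the $\Omega$-vector space which corresponds to
  $W_K \otimes_F \Omega$ under Morita equivalence.  As modules over
  $K \otimes_F \Omega$, we have
  $U^n \cong W_K \otimes_F \Omega \cong (K \otimes_F \Omega)^n$.  Thus $U$ has
  the same composition factors as $K \otimes_F \Omega$, namely the characters
  $\iota$, each $[K:F]_i$ times.  Now apply additivity.

  (3) For a maximal subfield $K$, the composition
  $K_2(A) \to K_2(A_K) \to K_2(A)$ is multiplication by $[K:F]=n$.
\end{proof}

We will use two further results, each of them once.
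\begin{thm*}[Suslin \cite{Sus}]
  There is a homomorphism $\Nrd:K_2(A) \to K_2(F)$ which commutes with
  extension of the base field and is the Morita isomorphism when $A$ is split.
\end{thm*}
\begin{thm*}[Rehmann \cite{Reh}; see also \cite{RS}]
  Let $D$ be a division ring.  The subgroup $U(D) \subseteq \St(D)$ generated
  by the elements $c(u,w)$, $u,w \in D^*$, contains $K_2(D)$.  It is presented
  by these generators and the relations
  \begin{gather*}
    c(u,1-u)=1 \quad (u \neq 1), \qquad
    c(uv,w)=c(uvu^{-1},uwu^{-1})\,c(u,w), \\
    c(u,vw)\,c(v,wu)\,c(w,uv)=1.
  \end{gather*}
\end{thm*}

\section{Abelian crossed products} \label{S:alg}

In this section we recall the construction of \cite{AS}, in graded form, and
find commutator relations among its monomials.

Let $L/F_0$ be a Galois extension with group
$G=\Z/n_1 \times \cdots \times \Z/n_r$ of order $n$; we write $G$
multiplicatively.  Let $\Gamma=\Z^r$, with standard basis
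$\epsilon_1,\ldots,\epsilon_r$.  Denote the projection $\Gamma \to G$ by
$\gamma \mapsto \bar\gamma$ and its kernel by $\Gamma_0$.  Let $\beta$ be a
normalized $2$-cocycle on $G$ with values in $L^*$; we use the same letter for
its class.  The associated crossed product is
$$B=\bigoplus_{g \in G} Le_g,\qquad e_ga=g(a)e_g \quad (a \in L),\qquad
e_ge_h=\beta(g,h)e_{gh}.$$
In the Laurent polynomial ring $B[s_1^{\pm1},\ldots,s_r^{\pm1}]$, put
$$x_\gamma=e_{\bar\gamma}s^\gamma,\qquad t_i=s_i^{n_i},\qquad
\mathcal{R}=\bigoplus_{\gamma \in \Gamma} Lx_\gamma.$$
Then $\mathcal{R}$ is a $\Gamma$-graded ring.  Its nonzero homogeneous
elements, which we call \emph{monomials}, form a group $\cG$, and the degree
gives an exact sequence
$$1 \to L^* \to \cG \xrightarrow{\deg} \Gamma \to 0.$$
The ring $\mathcal{R}$ is free of rank $n^2$ over its central subring
$F_0[t_1^{\pm1},\ldots,t_r^{\pm1}]$.  Let $F=F_0(t_1,\ldots,t_r)$, and let
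$D=D(L,\beta)$ be the extension of scalars of $\mathcal{R}$ to $F$.

\begin{lem} \label{lem:D}
  The ring $D$ is a central division algebra of degree $n$ over $F$.  There is
  a homomorphism $\ell:D^* \to \cG$ which is the identity on $\cG$.
\end{lem}
\begin{proof}
  Choose a set-theoretic section $\gamma:G \to \Gamma$ with $\gamma(1)=0$.
  The elements $x_{\gamma(g)}$ exhibit $D$ as the crossed product for the
  Galois extension $L(t_1,\ldots,t_r)/F$ with cocycle
  \begin{equation} \label{eq:cocycle}
    (g,h) \mapsto \beta(g,h)\,s^{\gamma(g)+\gamma(h)-\gamma(gh)}.
  \end{equation}
  So $D$ is central simple of degree $n$.  Order $\Gamma$ lexicographically and
  let $\ell(f)$ be the lowest term of a nonzero $f \in \mathcal{R}$.  Since
  monomials are invertible, $\mathcal{R}$ is a domain and $\ell$ is
  multiplicative.  Hence $D$ is a finite-dimensional domain, that is, a
  division algebra, and $\ell$ extends to fractions with central denominators.
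\end{proof}

The proof of Theorem \ref{thmB} rests on two properties of $\beta$.
\begin{defn}
  Suppose $G=(\Z/p)^r$.  We call $\beta \in H^2(G,L^*)$ \emph{induced} if it is
  a sum of corestrictions from proper subgroups of $G$.  We call it
  \emph{rigid} if $p \cdot \res_H\beta \neq 0$ for every subgroup
  $H \subseteq G$ of order $p^2$.
\end{defn}
For a rigid class, $p \cdot \res_H\beta \neq 0$ for every noncyclic $H$.  This
property will be used in the next section.  The other one gives relations.

\begin{lem} \label{lem:relation}
  Suppose that $G=(\Z/p)^r$ and that $\beta$ is induced.  For all
  $\gamma,\delta \in \Gamma$ there are finitely many $y_j \in \cG$ and
  $a_j \in L^*$ such that
  $$[x_\gamma,x_\delta]\prod_j[y_j,a_j]=1.$$
\end{lem}
\begin{proof}
  Let $J \subseteq L^*$ be the subgroup generated by the elements $g(a)/a$.
  Every element of $J$ is a product of commutators $[y,a]$ with $y \in \cG$ and
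  $a \in L^*$.  Also,
  $[x_\gamma,x_\delta]=\beta(\bar\gamma,\bar\delta)/\beta(\bar\delta,\bar\gamma)$.
  So we must show that this quotient is trivial in $C=L^*/J$.

  The action of $G$ on $C$ is trivial.  Hence a class $\eta \in H^2(G,C)$ has a
  bimultiplicative commutator pairing $(g,h) \mapsto \eta(g,h)/\eta(h,g)$.  The
  pairing depends additively on $\eta$, and it is killed by $p$ because $G$ is.
  It is therefore enough to see that the image of $\beta$ in $H^2(G,C)$ is
  divisible by $p$.  Any subgroup $H$ is a retract of $G$, so
  $\res:H^2(G,C) \to H^2(H,C)$ is onto.  Since $\cores \circ \res=[G:H]$, every
  corestriction from a proper subgroup is divisible by $p$, as required.
\end{proof}

\section{Surfaces and splitting fields} \label{S:theta}

Throughout this section $G=(\Z/p)^r$, so that $n=p^r$ and $\Gamma_0=p\Gamma$,
and $D=D(L,\beta)$.

Let $\hat F=F_0((t_1))\cdots((t_r))$.  This field has a Henselian valuation $v$
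which is trivial on $F_0$, has residue field $F_0$, and is normalized by
$v(t_i)=p\epsilon_i$.  Its value group is $\Gamma_0$, with a lexicographic
order.  Let $\Omega$ be an algebraic closure of $\hat F$ containing $L$.  The
valuation extends uniquely to $v:\Omega^* \to \Q^r$, and it is trivial on $L$.
We refer to \cite[Appendix A]{TW} for commutative valuation theory.

If $a \in \Omega \setminus \{0,1\}$, then either one of $v(a)$ and $v(1-a)$ is
zero, or the two are equal.  By Matsumoto's theorem there is thus a
homomorphism
$$\theta_\Omega:K_2(\Omega) \to \Lambda^2\Q^r,\qquad
\{a,b\} \mapsto v(a) \wedge v(b).$$
\begin{defn}
  Put $\theta=\frac1n\,\theta_\Omega \circ \rho:K_2(D) \to \Lambda^2\Q^r$.
\end{defn}
For a lattice $\Gamma' \subset \Q^r$, we regard $\Lambda^2\Gamma'$ as a
subgroup of $\Lambda^2\Q^r$.

\subsection*{The value on a surface}
\begin{prop} \label{prop:surface}
  Let $u_i,w_i \in \cG$ satisfy $\prod_i[u_i,w_i]=1$, and let
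  $\xi=\prod_i c(u_i,w_i) \in K_2(D)$.  Then
  $$\theta(\xi)=\sum_i \deg u_i \wedge \deg w_i.$$
\end{prop}
\begin{proof}
  Recall that $H_2(T)=\Lambda^2T$ for any abelian group $T$.  Under this
  identification, a surface whose standard generators go to $a_i,b_i \in T$ has
  class $\sum_i a_i \wedge b_i$.  Let $T$ now be the diagonal subgroup of
  $SL_{3n}(\Omega)$, with coordinates $\pi_j:T \to \Omega^*$.  By Lemma
  \ref{lem:star}, the composition of $H_2(T) \to K_2(\Omega)$ with
  $\theta_\Omega$ equals
  \begin{equation} \label{eq:torus}
    \sum_{j=1}^{3n}(v \circ \pi_j)_*:H_2(T) \to H_2(\Q^r)=\Lambda^2\Q^r.
  \end{equation}

  The relation $\prod_i[d_{u_i},d'_{w_i}]=1$ gives a closed oriented surface
  $\Sigma$ and a homomorphism
  $$f=\diag(f_1,f_2,f_3):\pi_1\Sigma \to E_3(D),\qquad f_k:\pi_1\Sigma \to \cG,$$
  with $f_*[\Sigma]=\xi$.  Let $\Sigma' \to \Sigma$ be a finite cover, of degree
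  $d$ say, on whose fundamental group all three maps $\deg \circ f_k$ take
  values in $\Gamma_0$.  On this subgroup the values of the $f_k$ have the form
  $at^\mu$ with $a \in L^*$, so they lie in the maximal subfield
  $L(t_1,\ldots,t_r)$.

  Choose the isomorphism $D_\Omega \cong M_n(\Omega)$ so that this subfield
  acts diagonally.  Then $at^\mu$ becomes $\diag(g(a)t^\mu)_{g \in G}$, and
  each of its $n$ entries has value $\deg(at^\mu)$.  The map $\rho$ is induced
  by the resulting homomorphism $E(D) \to SL(\Omega)$, which sends
  $f(\pi_1\Sigma')$ into $T$.  So \eqref{eq:torus} gives
  $$d\,\theta(\xi)=\theta(f_*[\Sigma'])=\sum_{k=1}^3(\deg \circ f_k)_*[\Sigma']
  =d\sum_{k=1}^3(\deg \circ f_k)_*[\Sigma].$$
  In the last sum, the term $k=1$ is $\sum_i \deg u_i \wedge \deg w_i$.  The
  other two terms vanish, because each of $f_2$ and $f_3$ kills one generator
  in every standard pair.  Dividing by $d$ finishes the proof.
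\end{proof}

\subsection*{The value on a transfer}
\begin{lem} \label{lem:split}
  Suppose $\beta$ is rigid.  Let $K \subset \Omega$ be a finite extension of
  $\hat F$ which splits $D$, and let $\Gamma_K=v(K^*)$.  Then
  $$\frac{[K:\hat F]}{n}\,\Lambda^2\Gamma_K \subseteq p\,\Lambda^2\Gamma.$$
\end{lem}
\begin{proof}
  Let $K_0$ be the residue field of $K$, let $H=\Gal(LK/K) \subseteq G$, and
  let $\Gamma_H \subseteq \Gamma$ be the preimage of $H$.  The minimal
  polynomial of a primitive element of $L/F_0$ is separable.  By Hensel's
  lemma, its irreducible factors over $K$ reduce to its irreducible factors
  over $K_0$.  It follows that $LK$ has value group $\Gamma_K$ and residue
  field $LK_0$, and that $H=\Gal(LK_0/K_0)$.  In particular, $L \cap K_0=L^H$.
  Put
  $$f=[K_0:L^H]=[LK_0:L].$$

  Since $K$ splits $D$, the restriction of the cocycle \eqref{eq:cocycle} to
  $H$ is a coboundary with values in $(LK)^*$.  That is, there are
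  $b_g \in (LK)^*$ such that
  \begin{equation} \label{eq:split}
    \beta(g,h)\,s^{\gamma(g)+\gamma(h)-\gamma(gh)}=b_g\,g(b_h)\,b_{gh}^{-1}
    \qquad (g,h \in H).
  \end{equation}
  We draw two conclusions from this equation.

  First, apply $v$, which is $H$-invariant.  We find that
  $g \mapsto v(b_g)-\gamma(g)$ is a homomorphism from the finite group $H$ to
  $\Q^r$, and so it is zero.  Therefore $\Gamma_H \subseteq \Gamma_K$.  Put
  $e=[\Gamma_K:\Gamma_H]$.  Choose a basis $\delta_i$ of $\Gamma_K$ and
  positive integers $q_i$ such that the $q_i\delta_i$ form a basis of
  $\Gamma_H$.  Then $q_iq_j$ divides $e$ for $i \neq j$, whence
  \begin{equation} \label{eq:index}
    e\,\Lambda^2\Gamma_K \subseteq \Lambda^2\Gamma_H.
  \end{equation}

  Second, $s^{p\gamma(g)}$ lies in $F$, and $u_g=b_g^p\,s^{-p\gamma(g)}$ has
  value $0$.  The $p$th power of \eqref{eq:split} reads
  $\beta(g,h)^p=u_g\,g(u_h)\,u_{gh}^{-1}$.  Reduce this to the residue field
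  $LK_0$ and apply the norm from $LK_0$ to $L$, which commutes with $H$.  This
  shows that $fp \cdot \res_H\beta=0$ in the $p$-primary group $H^2(H,L^*)$.
  As $\beta$ is rigid, either $p$ divides $f$ or $H$ is cyclic.  If $H$ is
  cyclic, then $\Gamma_H=\Z\delta+p\Gamma$ for some $\delta \in \Gamma$, so
  $\Lambda^2\Gamma_H \subseteq p\Lambda^2\Gamma$.  In both cases,
  \begin{equation} \label{eq:residue}
    f\,\Lambda^2\Gamma_H \subseteq p\,\Lambda^2\Gamma.
  \end{equation}

  By Ostrowski's theorem, the degree of a finite extension of a Henselian field
  is a multiple of the product of the ramification index and the residue
  degree.  For $K/\hat F$ this product is
  $$[\Gamma_K:\Gamma_0]\,[K_0:F_0]=e|H| \cdot f[G:H]=nef.$$
  So $[K:\hat F]/n$ is a multiple of $ef$, and the lemma follows from
  \eqref{eq:index} and \eqref{eq:residue}.
\end{proof}

\begin{prop} \label{prop:mil}
  If $\beta$ is rigid, then $\theta(\Mil(D)) \subseteq p\,\Lambda^2\Gamma$.
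\end{prop}
\begin{proof}
  The map $\theta$ factors through $K_2(D_{\hat F})$, and $\Mil(D)$ maps into
  $\Mil(D_{\hat F})$.  By Lemma \ref{lem:transfer}(1), it suffices to consider
  $\tr_K\{a,b\}$, where $K \subset \Omega$ is a finite extension of $\hat F$
  which splits $D$.  Since $\hat F$ is Henselian, every $\hat F$-embedding of
  $K$ in $\Omega$ preserves $v$.  Thus by Lemma \ref{lem:transfer}(2) the value
  on this element is
  $$\frac{[K:\hat F]}{n}\,v(a) \wedge v(b),$$
  and Lemma \ref{lem:split} applies.
\end{proof}

Together, the two computations give the following criterion.
\begin{thm} \label{thm:criterion}
  Suppose $\beta$ is both induced and rigid.  Then for $i<j$ there is a class
  $\xi_{ij} \in K_2(D)$, coming from a commutator relation in $E_3(D)$, such
  that
  $$\theta(\xi_{ij})=\epsilon_i \wedge \epsilon_j \notin \theta(\Mil(D)).$$
  Moreover, $K_2(D)/\Mil(D)$ maps onto $(\Z/p)^{\binom r2}$.
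\end{thm}
\begin{proof}
  Apply Lemma \ref{lem:relation} with $\gamma=\epsilon_i$ and
  $\delta=\epsilon_j$, and let $\xi_{ij}$ be the class of the resulting
  relation.  Elements of $L^*$ have degree $0$, so Proposition
  \ref{prop:surface} gives $\theta(\xi_{ij})=\epsilon_i \wedge \epsilon_j$.  By
  Proposition \ref{prop:mil}, this is not in $\theta(\Mil(D))$, and $\theta$
  induces a homomorphism
  \begin{equation} \label{eq:quotient}
    K_2(D)/\Mil(D) \to \Lambda^2\Q^r/p\Lambda^2\Gamma.
  \end{equation}
  Its image is killed by $n$, by Lemma \ref{lem:transfer}(3), and is therefore
  finite.  It contains
  $\Lambda^2\Gamma/p\Lambda^2\Gamma \cong (\Z/p)^{\binom r2}$.  Finally, any
  subgroup of a finite abelian group is isomorphic to a quotient of it.
\end{proof}

\section{Classes which are induced and rigid} \label{S:ex}

We give two constructions of classes to which Theorem \ref{thm:criterion}
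applies.  Both have the form $\beta=\sum_H\cores_H^G\beta_H$, where $H$ runs
over the subgroups of order $p^2$ in $G=(\Z/p)^r$.  For $r \geq 3$ these
subgroups are proper, so $\beta$ is induced and only rigidity needs checking.

\subsection*{Number fields}
We use two facts from class field theory \cite{AT}.  The first is the
Grunwald--Wang theorem for prime exponent, where it has no exceptional case:
for a finite set $S$ of places of a number field $k$, the map
$H^1(k,\Z/p) \to \prod_{\mathfrak p \in S}H^1(k_{\mathfrak p},\Z/p)$ is onto.
The second is that Brauer classes over a number field are classified by their
local invariants, subject to these summing to zero.  Restriction multiplies an
invariant by the local degree, and corestriction adds the invariants above a
given place.

\begin{prop} \label{prop:number}
  Let $k$ be a number field and $r \geq 3$.  There are a Galois extension $L/k$
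  with group $G=(\Z/p)^r$ and a class in $H^2(G,L^*)$ which is induced and
  rigid.
\end{prop}
\begin{proof}
  Infinitely many finite places of $k$ split completely in $k(\mu_p)$, and the
  completion at each of them has a Galois extension with group $(\Z/p)^2$.  For
  each $H \subset G$ of order $p^2$ choose two such places $\mathfrak p_H$ and
  $\mathfrak p'_H$, all distinct.  At each of the two, choose a surjection from
  the local absolute Galois group onto $H$.  By the Grunwald--Wang theorem,
  applied to each coordinate of $G$, these are the restrictions of a single
  homomorphism from the absolute Galois group of $k$ to $G$.  It is onto, since
  the subgroups $H$ generate $G$.  Let $L$ be the corresponding field.

  The places $\mathfrak p_H$ and $\mathfrak p'_H$ have decomposition group $H$,
  so they split completely in $L^H$.  Choose places $\mathfrak P$ and
  $\mathfrak P'$ of $L^H$ above them.  Let $\beta_H \in \Br(L^H)$ have
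  invariant $1/p^2$ at $\mathfrak P$, invariant $-1/p^2$ at $\mathfrak P'$, and
  invariant $0$ elsewhere.  The extension $L/L^H$ has local degree $p^2$ at
  both places, so it splits $\beta_H$; that is, $\beta_H \in H^2(H,L^*)$.  Now
  $\beta=\sum_H\cores_H^G\beta_H$ has invariant $1/p^2$ at $\mathfrak p_H$.
  Hence $\res_H\beta$ has invariant $1/p^2$ at $\mathfrak P$, and $\beta$ is
  rigid.
\end{proof}

\subsection*{Function fields of tori}
Let $k$ be any field and $G$ any finite group.  A \emph{$G$-lattice} is a
$G$-module $M$ which is free of finite rank over $\Z$.  Let $k(M)$ be the field
of fractions of the group algebra $k[M]$.  If $M$ is faithful, then $k(M)$ is
Galois with group $G$ over its fixed field, which is finitely generated over
$k$.

\begin{lem} \label{lem:lattice}
  Let $M$ be a $G$-lattice and $L=k(M)$.
  \begin{enumerate}
  \item For each subgroup $H \subseteq G$, the map $H^2(H,M) \to H^2(H,L^*)$ is
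    injective.
  \item Let $\ph:M \to Q$ be a map of $G$-modules which induces the zero map
    $H^1(H,M) \to H^1(H,Q)$ for each subgroup $H$.  Then $\ph$ extends to a map
    of $G$-modules $L^* \to Q$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The ring $k[M]$ has unique factorization, and its group of units is
  $k^* \times M$.  So there is an exact sequence of $G$-modules
  $$0 \to M \to L^*/k^* \to \Div \to 0,$$
  where $\Div \cong \bigoplus_j\Z[G/H_j]$ is free on the prime divisors.  Since
  $\Div$ is a permutation module, $H^1(H,\Div)=0$.  Thus $H^2(H,M)$ injects
  into $H^2(H,L^*/k^*)$, which implies (1).

  The sequence has a class in $\Ext^1_G(\Div,M)=\prod_jH^1(H_j,M)$.  The
  obstruction to extending $\ph$ over $L^*/k^*$ is the image of this class in
  $\Ext^1_G(\Div,Q)=\prod_jH^1(H_j,Q)$.  This proves (2).
\end{proof}

For $H \cong (\Z/p)^2$, write $H=\Phi/\Phi_0$ with $\Phi$ free of rank two, and
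let $R_H=\Phi_0/[\Phi_0,\Phi_0]$ be the relation module.  It fits into an exact
sequence \cite[II.5]{Bro}
$$0 \to R_H \to \Z[H]^2 \to \Z[H] \to \Z \to 0.$$
So $R_H$ is a lattice with $R_H \otimes \Q \cong \Q[H] \oplus \Q$.  Dimension
shifting in Tate cohomology gives
\begin{equation} \label{eq:relmod}
  H^2(H,R_H) \cong \Z/p^2,\qquad H^1(H',R_H)=0\quad\text{for all }H' \subseteq H.
\end{equation}

\begin{prop} \label{prop:tori}
  Let $k$ be any field, $r \geq 3$ and $G=(\Z/p)^r$.  There are a faithful
  $G$-lattice $M$ and a class in $H^2(G,k(M)^*)$ which is induced and rigid.
\end{prop}
\begin{proof}
  Let $M=\bigoplus_H\Ind_H^GR_H$.  It is faithful, since $M \otimes \Q$
  contains the regular representation.  As an $H$-module,
  $\Ind_H^GR_H=\bigoplus_{g \in G/H}gR_H$.  Let $\beta_H \in H^2(H,M)$ generate
  the direct summand $H^2(H,R_H)$, and put $\beta=\sum_H\cores_H^G\beta_H$.

  Fix $H$.  The terms belonging to other subgroups take values in other
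  summands of $M$.  The remaining term restricts to
  $\sum_{g \in G/H}g\beta_H$, and $g\beta_H$ takes values in $gR_H$.  So the
  component of $\res_H\beta$ in $H^2(H,R_H)$ is $\beta_H$, which has order
  $p^2$.  By Lemma \ref{lem:lattice}(1), the image of $\beta$ in
  $H^2(G,k(M)^*)$ is rigid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
  We may assume that $k$ has a cyclic extension $k'$ of degree $m$.  A number
  field always has one.  In general, replace $k$ by the subfield of
  $k(y_1,\ldots,y_m)$ fixed by a cyclic permutation of the variables.

  Choose $L/F_0$ and $\beta$ by Proposition \ref{prop:number} if $k$ is a
  number field, and by Proposition \ref{prop:tori} otherwise.  By Theorem
  \ref{thm:criterion}, the algebra $D_1=D(L,\beta)$ of degree $p^r$ over
  $F=F_0(t_1,\ldots,t_r)$ has the required property.

  Since $k$ is algebraically closed in $F_0$, the extension $k'F_0/F_0$ is
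  cyclic of degree $m$.  Lemma \ref{lem:D}, in one variable, gives a division
  algebra of degree $m$ over $F_0(t_1)$.  It extends to a division algebra
  $D_2$ over the purely transcendental extension $F$.  As the degrees are
  coprime, $D=D_1 \otimes_F D_2$ is a division algebra of degree $n$.
  Extension and restriction of scalars give maps
  $$K_2(D_1)/\Mil(D_1) \to K_2(D)/\Mil(D) \to K_2(D_1)/\Mil(D_1)$$
  whose composition is multiplication by $m^2$.  The outer group is killed by
  $p^r$, so the second map is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
  Take $k=\Q$ and $r=3$ in Proposition \ref{prop:number}.  Let $D=D(L,\beta)$,
  and let $\xi=\xi_{12}$ be the class from Theorem \ref{thm:criterion}.
  Suppose that $\Nrd\xi=\sum_jN_{K_j/F}\{a_j,b_j\}$ for some finite splitting
  fields $K_j$.  Extend scalars to $\Omega$.  The left side becomes
  $\rho(\xi)$.  By Lemma \ref{lem:transfer}(2), applied to both $A=F$ and
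  $A=D$, the right side becomes $\rho\big(\sum_j\tr_{K_j}\{a_j,b_j\}\big)$.
  Hence $\theta(\xi) \in \theta(\Mil(D))$, a contradiction.
\end{proof}

\subsection*{Two consequences}
\begin{cor} \label{cor:higher}
  For every $q \geq 2$ and every prime $p$, there is a central division algebra
  of degree $p^3$ whose group $K_q$ is not generated by transfers from finite
  splitting fields.
\end{cor}
\begin{proof}
  The case $q=2$ is Theorem \ref{thmB}.  Suppose that $D/F$ is an example for
  $q$; we show that $D((t))/F((t))$ is an example for $q+1$.  Consider the
  localization sequence \cite[\S5]{Qui}
  $$K_{q+1}(D((t))) \xrightarrow{\partial} K_q(D) \to K_q(D[[t]]).$$
  The second map is zero, by additivity applied to the sequences
  $0 \to W[[t]] \xrightarrow{t} W[[t]] \to W \to 0$.  So $\partial$ is onto.

  Let $K/F((t))$ be a finite splitting field, with residue field $K_0$.  The
  Severi--Brauer variety of $D$ is proper and has a $K$-point, so it has a
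  $K_0$-point, and $K_0$ splits $D$.  The valuation ring of $K$ is finite over
  $F[[t]]$, so restriction of scalars gives a map of localization sequences.
  Thus $\partial$ carries the image of $\tr_K$ into the image of $\tr_{K_0}$.
  These images do not generate $K_q(D)$, and the claim follows.
\end{proof}

\begin{cor} \label{cor:ext}
  Let $D$ be as in Theorem \ref{thm:criterion}, with $r \geq 3$, and let
  $N \geq 3$.  Then $E_N(D)$ has a non-split central extension with finite
  kernel in which the preimage of every abelian subgroup is abelian.
\end{cor}
\begin{proof}
  Push out $\St(D)$ along the map from $K_2(D)$ onto the image of
  \eqref{eq:quotient}, and restrict the result to $E_N(D)$.  Lifts of commuting
  matrices commute, by Lemma \ref{lem:star}.  The relation defining $\xi_{12}$
  holds in $E_3(D)$ but fails for the lifts, so the extension does not split.
\end{proof}

\section{Degrees divisible by an odd square} \label{S:square}

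It remains to prove Theorem \ref{thmA} for $n=p^2m$, where $p$ is an odd prime
and $m \geq 1$ is arbitrary.  We first describe a finite group $P$, and then an
algebra whose multiplicative group maps to it.

Let $V$ be the $\F_p$-vector space with basis $x,y,a,b$, and put
$$\omega=x \wedge a-y \wedge b \in \Lambda^2V.$$
Since $p$ is odd, the free group of class two and exponent $p$ on $x,y,a,b$ has
abelianization $V$ and commutator subgroup $\Lambda^2V$.  Let $P$ be its
quotient by the central subgroup spanned by $a \wedge b$ and $\omega$.  Thus
$[a,b]=1$ and $[x,a]=[y,b]$ in $P$.

\begin{lem} \label{lem:P}
  If two elements of $P$ commute, then the exterior product of their images in
  $V$ is a multiple of $a \wedge b$.
\end{lem}
\begin{proof}
  The product has the form $\eta=\lambda\,a \wedge b+\mu\,\omega$.  It is
  decomposable, so
  $$0=\eta \wedge \eta=-2\mu^2\,x \wedge a \wedge y \wedge b.$$
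  Hence $\mu=0$.
\end{proof}

Let $Q \subset P$ be generated by $a$, $b$ and $[P,P]$.  This is an elementary
abelian normal subgroup.  The quotient $G_0=P/Q \cong (\Z/p)^2$ is generated by
the images $\sigma$ and $\tau$ of $x$ and $y$, and it acts on $Q$ by
conjugation.  Put $S=\sigma-1$ and $T=\tau-1$ in $\Z[G_0]$.  Since $P$ has class
two and exponent $p$, the module $Q$ is killed by $p$ and by the ideal
$(S,T)^2$.  In it we have $Sa=Tb$.  So there is a map of $G_0$-modules
$$\ph:M_0=\big(\Z[G_0]\,a \oplus \Z[G_0]\,b\big)\big/\Z[G_0](Sa-Tb)
\longrightarrow Q$$
which sends $a$ to $a$ and $b$ to $b$.

\begin{lem} \label{lem:H1}
  The module $M_0$ is a lattice, and $\ph$ induces the zero map
  $H^1(H,M_0) \to H^1(H,Q)$ for every subgroup $H \subseteq G_0$.
\end{lem}
\begin{proof}
  There is an exact sequence
  $$0 \to \Z \to \Z[G_0] \xrightarrow{h \mapsto (hS,-hT)} \Z[G_0]^2 \to M_0
  \to 0,$$
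  in which $1 \in \Z$ goes to the sum of the elements of $G_0$.  If $hS$ and
  $hT$ are divisible by an integer $q$, then $h$ is congruent modulo $q$ to a
  multiple of this sum.  So $M_0$ is torsion-free.  The sequence also gives
  $H^1(H,M_0) \cong H^3(H,\Z)$, which vanishes for cyclic $H$.  This leaves the
  case $H=G_0$.

  Let $z:G_0 \to M_0$ be a cocycle.  By the cyclic case we may change $z$ by a
  coboundary so that $z(\sigma)=0$, and we may then write $z(\tau)=T(fa+gb)$
  with $f,g \in \Z[G_0]$.  Because $\sigma$ and $\tau$ commute, $Sz(\tau)=0$.
  This means that for some $h \in \Z[G_0]$,
  $$STf=Sh,\qquad STg=-Th.$$
  Hence $Tf-h$ is a multiple of $1+\sigma+\cdots+\sigma^{p-1}$, and $Sg+h$ is a
  multiple of $1+\tau+\cdots+\tau^{p-1}$.  Reducing to
  $\F_p[G_0]=\F_p[S,T]/(S^p,T^p)$ and adding, we get
  $$Tf+Sg \in (S^{p-1},T^{p-1}) \subseteq (S,T)^2,$$
  where the inclusion uses $p \geq 3$.  So the constant terms of $f$ and $g$
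  vanish modulo $p$.  Since $p$ and $(S,T)^2$ kill $Q$, it follows that
  $\ph(z(\tau))=0$.  The cocycle $\ph \circ z$ vanishes on both generators and
  is therefore zero.
\end{proof}

Let $\Phi$ be the free group on $x$ and $y$, and let $\Phi_0$ be the kernel of
$\Phi \to G_0$.  Then $\Pi_0=\Phi/[\Phi_0,\Phi_0]$ is an extension of $G_0$ by
the relation module $R_{G_0}$.  Let $C$ be a cyclic group of order $m$, and put
$$G=G_0 \times C,\qquad M=M_0 \oplus R_{G_0} \oplus \Z[C],\qquad
\Pi=(M_0 \rtimes \Pi_0) \times (\Z[C] \rtimes C).$$
Thus $M$ is a faithful $G$-lattice and $\Pi$ is an extension of $G$ by $M$.
The map $\Phi \to P$ sends $\Phi_0$ into the abelian group $Q$, so it factors
through $\Pi_0$.  Together with $\ph$, and with the trivial map on
$\Z[C] \rtimes C$, it defines a homomorphism $\Pi \to P$, which we still call
$\ph$.  Its restriction $M \to Q$ is a map of $G$-modules, where $C$ acts
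trivially on $Q$.

Choose a section $g \mapsto e_g$ of $\Pi \to G$ with $e_1=1$.  Let $L=k(M)$,
and let $\beta$ be the cocycle of this section, with values in $M \subset L^*$.
By Lemma \ref{lem:D}, $D=D(L,\beta)$ is a central division algebra of degree
$p^2m$ over a finitely generated extension of $k$.  Let
$\hat x,\hat y \in \cG$ be monomials which become the elements $x,y$ of
$\Pi=\bigcup_gMe_g$ when all the $s_i$ are set equal to $1$.  We regard $a$ and
$b$ as elements of $L^* \subset D^*$.

\begin{lem} \label{lem:psi}
  There is a homomorphism $\psi:D^* \to P$ which sends $\hat x,\hat y,a,b$ to
  $x,y,a,b$.
\end{lem}
\begin{proof}
  We check that $\ph:M \to Q$ satisfies the hypothesis of Lemma
  \ref{lem:lattice}(2).  It is zero on $\Z[C]$.  The other two summands are
  torsion-free with trivial action of $C$.  So a $1$-cocycle on
  $H \subseteq G$ with values in either of them vanishes on $H \cap C$, and is
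  inflated from the image of $H$ in $G_0$.  For subgroups of $G_0$, the
  hypothesis holds by Lemma \ref{lem:H1} and \eqref{eq:relmod}.

  Hence $\ph|_M$ extends to a $G$-equivariant homomorphism
  $\tilde\ph:L^* \to Q$.  The formula $ue_g \mapsto \tilde\ph(u)\ph(e_g)$ then
  defines a homomorphism from the group $\bigcup_gL^*e_g$ to $P$ which extends
  $\ph:\Pi \to P$.  Let $\psi$ be the composition
  \[
    D^* \xrightarrow{\ \ell\ } \cG \xrightarrow{s_i \mapsto 1}
    \bigcup_gL^*e_g \longrightarrow P. \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
  If $8$ divides $n$, the theorem follows from Theorem \ref{thmB}, because
  $\Sym(D) \subseteq \Mil(D)$.  Otherwise $n=p^2m$ with $p$ odd, and we take
  the algebra $D$ just constructed.  For $u \in D^*$, let $\bar u$ be the image
  of $\psi(u)$ in $V$.  Consider the assignment
  $$c(u,w) \mapsto \bar u \wedge \bar w \in \Lambda^2V/\F_p(a \wedge b).$$
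  It respects the second and third of Rehmann's relations, since
  $u \mapsto \bar u$ is a homomorphism to an abelian group.  By Lemma
  \ref{lem:P} it vanishes whenever $u$ and $w$ commute.  In particular, it
  respects the first relation.  So it defines a homomorphism on $U(D)$ which
  kills $\Sym(D)$.

  On the other hand, the relation $Sa=Tb$ in $M_0$ says that
  $$[\hat x,a]=\sigma(a)/a=\tau(b)/b=[\hat y,b]$$
  in $D^*$.  Therefore $\xi=c(\hat x,a)\,c(\hat y,b)^{-1}$ lies in $K_2(D)$.
  Our homomorphism sends $\xi$ to the class of $\omega$, which is not zero.
  Hence $\xi \notin \Sym(D)$.
\end{proof}

\end{document}
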